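\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\kB}{\mathfrak{B}}
\newcommand{\fM}{\mathbf{M}}
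\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sz}{\operatorname{sz}}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Kps}{\mathrm{Kps}}
\newcommand{\Kss}{\mathrm{Kss}}

\title{Modular heights on K-moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Odaka's modular height of a K-semistable log Fano pair over a number field is, up to a bounded function, a Weil height on the K-moduli space with respect to the CM line bundle. In particular, it has the Northcott property. The theorem follows from a coercivity estimate for the K-energy which is uniform over the moduli space and over all places. No assumption is made on the singularities (beyond klt), the automorphism groups, or the reductions modulo primes.
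\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

All boundaries in this article have rational coefficients.

\section{Introduction}

The Faltings height of an abelian variety is defined intrinsically, and its finiteness property comes from a comparison with a Weil height on the moduli space (\cite{Fal83}). Odaka \cite{Oda18} extended the definition to arbitrary polarized varieties. His \emph{modular height} is the infimum, over all metrized integral models, of an arithmetic version of the K-energy. For a Fano variety the infimum can be finite only in the K-semistable case (see \cite{AB24}), and K-semistable Fano varieties now have projective moduli spaces (e.g. \cite{Jia20, BLX22, Xu20, BX19, ABHLX20, CP21, XZ20, LXZ22}).

This leads to the problem of whether the modular height is a Weil height on the K-moduli space. The difficulty is that the infimum runs over all models at all primes, while no K-semistable reduction theorem is available in mixed characteristic to single out a best model. In this article we solve the problem affirmatively.

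Fix positive integers $n,N_0$ and a rational number $V>0$. Let $\mK:=\mK(n,V,N_0)$ be the class of pairs $(X,\Delta)$, over fields of characteristic zero, such that:
\begin{enumerate}
\item $(X,\Delta)$ is a K-semistable log Fano pair of dimension $n$;
\item $N_0\Delta$ is integral;
\item $(-K_X-\Delta)^n=V$.
\end{enumerate}
Let $M^{\Kps}$ be the corresponding K-moduli space, and let $h_{\CM}$ be an absolute logarithmic Weil height on $M^{\Kps}(\Qbar)$ for the CM line bundle. We write $h(X,\Delta)$ for the modular height (see Definition \ref{def: height}).

\begin{theorem}\label{main: Weil}{\rm (Theorem \ref{thm: Weil})}
There is a constant $C$ such that every $(X,\Delta)\in\mK$ defined over a number field satisfies
$$\Big|\,h(X,\Delta)-\frac{h_{\CM}([X,\Delta])}{(n+1)V}\,\Big|\le C.$$
\end{theorem}

\begin{corollary}\label{main: Northcott}{\rm (Corollary \ref{cor: Northcott})}
Up to isomorphism over $\Qbar$, only finitely many K-polystable pairs in $\mK$ have bounded modular height and are defined over number fields of bounded degree.
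\end{corollary}

Comparisons of this kind go back to Bost and Zhang \cite{Bos96, Zha96} for Chow semistable varieties in a fixed projective space. Over function fields of characteristic zero, the analogue of Theorem \ref{main: Weil} follows from the properness of K-moduli, since K-semistable fillings minimize the CM degree (see \cite{BX19, Xu25}, and also \cite{Fre26}). Over number fields, Hattori and Odaka \cite{HO22} show that certain models with sufficiently good reductions are minimizers. Andreasson and Berman \cite{AB24, AB25, AB24b} bound or compute heights of toric varieties, diagonal hypersurfaces, hyperplane arrangements and log curves. As far as we know, even the inequality $h(X,\Delta)>-\infty$ does not appear in the literature for an arbitrary K-semistable Fano variety.

The difference in Theorem \ref{main: Weil} splits into local terms. For each place $v$ of $\bQ$ we define a functional $\fM_v$ on semipositive $v$-adic metrics on $-K_X-\Delta$. It is the K-energy, with the additive constant fixed by a metric on the CM line bundle (see Definition \ref{def: local}).

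\begin{theorem}\label{main: local}{\rm (Theorem \ref{thm: coercive}, Corollary \ref{cor: local})}
There are constants $c_v\geq0$, equal to zero for all but finitely many $v$, such that
$$\big|\inf\nolimits_\phi\fM_v(\phi)\big|\le c_v$$
for every $(X,\Delta)\in\mK$ defined over an algebraic closure of $\bQ_v$. Moreover, $\fM_v$ is uniformly coercive modulo a bounded set of Fubini--Study metrics.
\end{theorem}

In particular, any model of a K-semistable log Fano pair minimizes the local K-energy at all but finitely many primes, in line with Odaka's minimization conjecture (see \cite{Oda18, HO22}).

The proof has two parts. In Sections \ref{sec: uniform}, \ref{sec: extension} and \ref{sec: sublevel} we prove a lower bound with an arbitrarily small linear loss. We pass from arbitrary metrics to basis type divisors, as in the variational and quantization approaches to K\"ahler--Einstein metrics (\cite{BBJ21, Zha24}). At finite places, the extension theorem needed for this is deduced from Bhatt's vanishing theorem \cite{Bha20}. In Section \ref{sec: coercive} we remove the loss, which is essential for pairs that are not K-stable. Given a metric, we add to the boundary a small multiple of a divisor adapted to that metric. The properness of the K-moduli space of the perturbed pairs then supplies a better reference metric.

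Our constants are not effective, and we do not address the sharp bounds conjectured in \cite{AB24}.

\section{Preliminaries}

A \emph{log Fano pair} is a geometrically integral projective klt pair $(X,\Delta)$ such that $L:=-K_X-\Delta$ is ample. It is \emph{K-semistable} if $\delta(X,\Delta)\geq1$, where $\delta=\inf_PA_{X,\Delta}(P)/S_{X,\Delta}(P)$ is the stability threshold. We refer to \cite{Xu25} for background.

\subsection{Bounded sets}

For a place $v$ of $\bQ$, put $F_v=\bC$ if $v=\infty$, and $F_v=\Qbar_p$ with $|p|=1/p$ if $v=p$. We fix embeddings $\Qbar\subset F_v$. For $a\in F_v^N$, let $|a|$ be the Euclidean norm if $v=\infty$ and the maximum norm otherwise.

An \emph{adelic constant} is a family $(c_v)$ of non-negative numbers, almost all zero. We use the \emph{additive} notation
$$x\lesssim y\quad\text{for}\quad x\le y+c_v,\qquad\qquad x\approx y\quad\text{for}\quad |x-y|\le c_v.$$
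The adelic constant may depend on the families, bounded sets and numerical parameters that have been fixed. It never depends on the fiber, on the sections or metrics chosen on it, or on the data $T$ and $\Sigma$ below.

Let $B$ be a separated scheme of finite type over $\Qbar$. A family $\kB$ of subsets $\kB_v\subset B(F_v)$ is \emph{bounded} if there are a finite affine open cover $B=\bigcup B_i$ and decompositions $\kB_v=\bigcup\kB_{v,i}$, with $\kB_{v,i}\subset B_i(F_v)$, such that $\log|f|\lesssim0$ on $\kB_{v,i}$ for each $f\in\mO(B_i)$. We use the following standard facts (see \cite[Section 2.6]{BG06}).
\begin{enumerate}
\item Such a decomposition then exists for every finite affine open cover. Hence estimates on bounded sets may be proved Zariski locally on $B$.
\item Images of bounded sets are bounded, and so are preimages under projective morphisms.
\item If $f_1,\dots,f_k\in\mO(B_i)$ have no common zero, then $\log|(f_1,\dots,f_k)|\approx0$ on $\kB_{v,i}$.
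\end{enumerate}

\subsection{Metrics and energy}

Let $L$ be an ample $\bQ$-line bundle on a normal projective $n$-fold $X$ over $F_v$. We write $X^{\an}$ for the complex or Berkovich analytification. Metrics are written additively: $|t|_\phi=|t|e^{-k\phi}$ for a local section $t$ of $kL$, and $\|t\|_\phi$ is the supremum norm. Sections $t=(t_1,\dots,t_N)$ of $kL$ without common zero define the Fubini--Study metric $\phi_t:=\frac1k\log|(t_1,\dots,t_N)|$.

We call a metric \emph{admissible} if it is continuous and psh (for $v=\infty$), or of the form $\phi_t$ (for $v=p$). Metrics induced by ample models are admissible. Admissibility is preserved by maxima and by adding constants in $\log|F_v^\times|$.

Let $\MA$ denote mixed Monge--Amp\`ere measures, normalized to have mass one (see \cite{CT09, BE21}). For admissible metrics $\rho$ and $\phi=\rho+u$, put
$$E(\phi,\rho):=\frac1{n+1}\sum_{i=0}^n\int u\,\MA(\phi^i,\rho^{n-i}),\qquad J(\phi,\rho):=\sup u-E(\phi,\rho)\ge0.$$
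The energy $E$ is a cocycle, is increasing in $\phi$, and satisfies
\begin{equation}\label{eq: energy}
E(\phi,\rho)\le\int u\,\MA(\rho),\qquad \sup u-\int u\,\MA(\phi)\le(n+1)J(\phi,\rho).
\end{equation}
For $0\ne t\in H^0(X,kL)$, integration by parts gives the Chern--Levine--Nirenberg inequality
\begin{equation}\label{eq: CLN}
\Big|\int\log|t|_\rho\,\big(\MA(\phi)-\MA(\rho)\big)\Big|\le nk\osc u,
\end{equation}
where $\osc u=\sup u-\inf u$. Each admissible metric induces a norm on the Deligne pairing $\langle L^{n+1}\rangle$. Replacing $\rho$ by $\phi$ multiplies this norm by $\exp(-(n+1)(L^n)E(\phi,\rho))$.

\subsection{Entropy}

Now let $(X,\Delta)$ be log Fano and $L=-K_X-\Delta$. Let $\sigma$ be a local generator of $r(K_X+\Delta)$, viewed also as a rational pluricanonical form. For $v=\infty$, a metric $\phi$ on $L$ defines the measure $\mu_\phi:=(|\sigma\wedge\bar\sigma|/|\sigma|_\phi^2)^{1/r}$.

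For $v=p$, a point $w\in X^{\an}$ is \emph{divisorial} if it comes from a geometrically irreducible component of the special fiber of a normal projective model $\mX/\mO_K$, with $K/\bQ_p$ finite, such that $\mX$ is smooth over $\mO_K$ at the generic point of this component. The sheaf $\omega_{\mX/\mO_K}$ defines a norm $|\cdot|_w$ on rational pluricanonical forms, and we put
$$A_\phi(w):=\tfrac1r\log\big(|\sigma|_\phi(w)/|\sigma|_w\big).$$
Every nonzero rational function is a constant times a unit at $w$. Hence
\begin{equation}\label{eq: dlog}
|d\log z_1\wedge\dots\wedge d\log z_n|_w\le1
\end{equation}
for all nonzero rational functions $z_i$. By the reduced fiber theorem \cite{BLR95}, $\MA(\phi)$ is supported on finitely many divisorial points, the \emph{Shilov points} of $\phi$. For admissible $\phi'$, the supremum of $\phi'-\phi$ is attained at one of them.

For a function $f$ and a subset $S\subset X^{\an}$ we define
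$$
\begin{array}{lll}
Z_\phi(f;S):=\frac12\log\int_Se^{2f}d\mu_\phi, & \Ent(\phi):=\frac12\int\log\frac{\MA(\phi)}{\mu_\phi}\,\MA(\phi) & (v=\infty),\\[2mm]
Z_\phi(f;S):=\sup_{w\in S}(f-A_\phi)(w), & \Ent(\phi):=\int A_\phi\,\MA(\phi) & (v=p).
\end{array}
$$
Here $w$ runs over divisorial points, and the entropy at $\infty$ is $+\infty$ unless $\MA(\phi)$ is absolutely continuous. We omit $S$ when $S=X^{\an}$, and we write
$$a_\phi(S):=-Z_\phi(0;S).$$
A \emph{test set} $\Sigma$ means $X^{\an}$ if $v=\infty$, and a finite set of divisorial points if $v=p$. At all places we have
$$Z_\phi(f;S)=Z_\rho(f-(\phi-\rho);S),\qquad Z_\phi(f;S\cup S')\lesssim\max\{Z_\phi(f;S),Z_\phi(f;S')\}.$$
If $\Sigma$ contains the support of $\MA(\phi)$, then (by Jensen's inequality when $v=\infty$)
\begin{equation}\label{eq: Jensen}
\Ent(\phi)\ge\int f\,\MA(\phi)-Z_\phi(f;\Sigma).
\end{equation}

\subsection{K-moduli}

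\begin{definition}
A \emph{framed family} consists of a reduced separated scheme $B$ of finite type over $\Qbar$, a flat projective family $f\colon(\mX,\Delta)\to B$ of $n$-dimensional log Fano pairs, a positive integer $r$ such that $H:=-r(K_{\mX/B}+\Delta)$ is a line bundle, and a finite tuple $s$ of sections of $H$ which embeds every fiber. Here $r\Delta$ is a relative Mumford divisor. For $b\in B(F_v)$, the \emph{reference metric} on $L=-K_{X_b}-\Delta_b$ is $\rho=\rho_b:=\phi_s$.
\end{definition}

By Kawamata--Viehweg vanishing, $f_*H^j$ is locally free and commutes with base change for $j\ge0$. We need the following results, due to the works cited in the introduction. See \cite{Xu25} for a complete account, and \cite{Zhu21} for the independence of the ground field.

\begin{theorem}\label{thm: moduli}
In a $\bQ$-Gorenstein family of log Fano pairs, $\min\{\delta,1\}$ is constructible and K-semistability is open. The class $\mK$ is parametrized by an Artin stack $\mM^{\Kss}$ of finite type over $\bQ$, which satisfies the existence part of the valuative criterion after finite base change. It has a projective good moduli space $M^{\Kps}$. The CM line bundle $\lambda:=-\langle L^{n+1}\rangle$ descends to an ample $\bQ$-line bundle on $M^{\Kps}$.
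\end{theorem}

\begin{lemma}\label{lem: gap}
There is a rational number $\gamma\in(0,1)$ such that every log Fano pair of dimension $n$ and volume $V$, with $N_0\Delta$ integral and $\delta\geq1-\gamma$, is K-semistable.
\end{lemma}

\begin{proof}
The pairs with these invariants and $\delta\ge1/2$ are log bounded by \cite{Jia20, XZ21}. By constructibility, $\min\{\delta,1\}$ takes finitely many values on them.
\end{proof}

Fix $r$ such that $H=rL$ is a very ample line bundle in all families in $\mM^{\Kss}$. Let $B_{\mK}$ be the reduced scheme of triples $(X,\Delta,s)$, where $(X,\Delta)\in\mK$ and $s$ is a basis of $H^0(X,H)$. It carries a framed family. We also fix $\ell$ such that $\ell\lambda$ is very ample on $M^{\Kps}$, and a $\bQ$-basis $(\Phi_i)$ of its sections. We take $h_{\CM}$ to be $1/\ell$ times the Weil height in this embedding.

\begin{definition}\label{def: local}
Let $(X,\Delta)\in\mK$ be defined over $F_v$, and let $\phi$ be admissible. Each $\Phi_i$ gives an element of the line $-\ell\langle L^{n+1}\rangle$, with Deligne norm $\|\Phi_i\|_\phi$. Put
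$$E_v(\phi):=\frac{\log|(\|\Phi_i\|_\phi)_i|}{\ell(n+1)V},\qquad \fM_v(\phi):=\Ent(\phi)-E_v(\phi),$$
using the Euclidean or the maximum norm according to $v$.
\end{definition}

Then $E_v(\phi)-E_v(\rho)=E(\phi,\rho)$, and $\fM_v$ is unchanged when a constant is added to $\phi$.

\subsection{Modular heights}

Let $(X,\Delta)$ be a log Fano pair of volume $V$ over a number field $K$. A \emph{metrized model} $(\mX,\bar\mL)$ consists of a normal flat projective model $\mX/\mO_K$, an ample $\bQ$-line bundle $\mL$ extending $L$, and a conjugation invariant family of admissible metrics $\phi_\iota$, for $\iota\colon K\to\bC$. With $\bar\Delta$ the closure of $\Delta$, we can write canonically
$$\mL+K_{\mX/\mO_K}+\bar\Delta=\sum_Pa_PP,$$
where $P$ runs over the components of the closed fibers. Let $q_P$ be the cardinality of the residue field of $\mO_K$ below $P$.

\begin{definition}\label{def: height}
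The \emph{arithmetic K-energy} of $(\mX,\bar\mL)$ is
$$h(\mX,\bar\mL):=\frac1{[K:\bQ]}\Big(-\frac{\bar\mL^{n+1}}{(n+1)V}+\frac1V\sum_Pa_P(\mL^n\cdot P)\log q_P+\sum_{\iota\colon K\to\bC}\Ent(\phi_\iota)\Big).$$
The \emph{modular height} $h(X,\Delta)$ is its infimum over all metrized models over all finite extensions of $K$.
\end{definition}

For $\Delta=0$, the expression in parentheses is $\frac1V(\frac n{n+1}\bar\mL^{n+1}+\bar K_{\mX/\mO_K}\cdot\bar\mL^n)$ whenever the latter is defined, with $K_X$ metrized by $\MA(\phi_\iota)$. Thus $h(\mX,\bar\mL)$ is the invariant of \cite{Oda18, AB24} up to a normalization depending only on $n$ and $V$. The formula does not require $\mX$ to be $\bQ$-Gorenstein, and we do not impose this.

\section{Uniform estimates in families}\label{sec: uniform}

In this section we fix a framed family over $B$ and a bounded set $\kB$ in $B$. All estimates concern fibers $X=X_b$ with $b\in\kB_v$. For $v=\infty$, related uniform estimates can be found in \cite{LWX18, DGG23}.

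Working locally on $B$, we choose linear combinations $x=(x_0,\dots,x_n)$ of $s$ without common zero. They define a finite morphism $\pi\colon\mX\to\bP^n_B$, of degree $d$ say. It is flat because the fibers are Cohen--Macaulay. The metric $\chi:=\phi_x$ satisfies $\chi\approx\rho$. Let $\Omega$ be the standard generator of $\omega_{\bP^n}(n+1)$, and put
\begin{equation}\label{eq: g}
g:=(\pi^*\Omega)^{r}\in H^0(\mX,H^q),\qquad q:=r(n+1)-1.
\end{equation}
This section is regular, since it is regular outside a subset of fiberwise codimension two. It is nonzero on each fiber.

\subsection{Norms of sections}

Fix $j\ge1$, and let $[t]$ denote the coordinate vector of $t\in H^0(X,H^j)$ in a local trivialization of $f_*H^j$.

\begin{lemma}\label{lem: norms}
For $0\neq t\in H^0(X,H^j)$, an admissible metric $\phi$, and $\alpha\in[0,1]$, we have:
\begin{enumerate}
\item $\log\|t\|_\rho\approx\int\log|t|_\rho\,\MA(\rho)\approx\log|[t]|$;
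\item $\sup(\phi-\rho+\alpha\log|t|_\rho)\gtrsim\sup(\phi-\rho)+\alpha\log\|t\|_\rho$.
\end{enumerate}
In particular, $\log\|g\|_\rho\approx0$.
\end{lemma}

\begin{proof}
The norm $\Nm t$ under $\pi$ is a form of degree $jd$ on $\bP^n$. Its coefficients are homogeneous polynomials of degree $d$ in $[t]$ over $\mO(B)$. They have no common zero with $t\ne0$, because the fibers are integral. Hence $\log\|\Nm t\|\approx d\log|[t]|$.

Let $\nu$ be the Fubini--Study probability measure on $\bP^n(\bC)$, or the Dirac mass at the Gauss point. Comparing the Mahler measure with the supremum norm in the fixed degree $jd$, we get
$$\int\log|t|_\chi\,\MA(\chi)=\frac1d\int\log|\Nm t|\,d\nu\approx\log|[t]|.$$
Clearly $\log\|t\|_\rho\lesssim\log|[t]|$. Thus (1) follows from $\chi\approx\rho$ and \eqref{eq: CLN}.

For (2), let $U(y)$ be the maximum of $\phi-\chi$ on $\pi^{-1}(y)$. Then $\int Ud\nu\gtrsim\sup U$. For $v=p$ this holds because the Shilov points of $\chi$ lie over the Gauss point. For $v=\infty$ it holds because $rU$ is a continuous $\omega_{\rm FS}$-psh function on $\bP^n$. At every point of $\pi^{-1}(y)$ we have
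$$\log|t|_\chi\ge\log|\Nm t|(y)-(d-1)\log\|t\|_\chi.$$
Adding $U(y)$ to $\alpha$ times the right side and integrating against $\nu$ proves (2).
\end{proof}

\begin{lemma}\label{lem: entropy}
We have $\Ent(\rho)\lesssim0$.
\end{lemma}

\begin{proof}
For each subset $I$ of $n+1$ members of $s$, let $\Omega_I$ be the corresponding pullback of $\Omega$. As in \eqref{eq: g}, $g_I:=\Omega_I^r$ is a section of $H^q$ on $\mX$, so $\log\|g_I\|_\rho\lesssim0$. For $v=\infty$, the measure $\MA(\rho)$ is a fixed multiple of $\sum_I|g_I|_\rho^{2/r}\mu_\rho$, and we are done.

Let $v=p$. By Noether normalization on the special fiber of the closure of $X$, there are linear combinations $x'_0,\dots,x'_n$ of $s$ with integral coefficients such that $\phi_{x'}=\rho$. Let $\pi'$ be the resulting projection. Then $\pi'^*\Omega$ is an integral combination of the $\Omega_I$. So for a Shilov point $w$ of $\rho$,
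$$A_\rho(w)\le\tfrac1r\max_I\log\|g_I\|_\rho-\log|\pi'^*\Omega|_w,$$
where the twist by $H^{n+1}$ is measured with $\rho$.

The point $w$ lies over the Gauss point. Over a large enough $K/\bQ_p$, the completed local rings of these two points form a finite extension of discrete valuation rings with a common uniformizer, of degree $d_w\le d$. The Jacobian of $\pi'$ generates its different. As the ramification index is one, the image of the trace is generated by the same power of the uniformizer as the different. This image contains ${\rm Tr}(1)=d_w$. Hence $|\pi'^*\Omega|_w\ge|d!|_p$, and $A_\rho(w)\lesssim0$.
\end{proof}

\subsection{Integrability}

\begin{proposition}\label{prop: klt}
Let $e\in H^0(\mX,H^j)$ be nonzero on every fiber, and let $\beta\in\bQ_{\ge0}$. Suppose that $(X_b,\Delta_b+\beta\dv e_b)$ is klt for every $b\in B$. Then
$$Z_\rho(-\beta\log|e|_\rho)\lesssim0.$$
\end{proposition}

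\begin{proof}
By noetherian induction, we may assume that $B$ is irreducible and prove the estimate only for those $b\in\kB_v$ which lie in some dense open subset. Put $\Gamma=\Delta+\beta\dv e$, and choose $r'$ such that $r'(K_{\mX/B}+\Gamma)$ is Cartier.

We apply weak semistable reduction (\cite{AK00}, starting from the toroidalization in \cite{ADK13}). It gives a projective alteration $B'\to B$ with $B'$ smooth, and a projective birational morphism $Y\to\mX':=\mX\times_BB'$, with the following properties. The morphism $Y\to B'$ is toroidal for strict toroidal structures, and is equidimensional with reduced fibers. The complement of the boundary of $Y$ embeds in the complement of $\Gamma$ in $\mX'$.

Fix a closed point $y\in Y$, and a generator $\sigma$ of $r'(K_{\mX'/B'}+\Gamma)$ near its image. View $\sigma$ as a rational section of $(\det\Omega^1_{Y/B'}(\log))^{r'}$. Its divisor near $y$ is $r'\sum a(P)P$, where $P$ runs over the boundary components. If $P$ is horizontal, then $a(P)>0$ since the generic fiber is klt. If $P$ is vertical, it dominates a boundary component $P'$ of $B'$, and $a(P)$ is its log discrepancy for $(\mX',\Gamma+f^*P')$. By inversion of adjunction, this pair is plt over the generic point of $P'$. So $a(P)\geq0$, and equality holds for at most one $P$ over each $P'$.

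The function $a$ is linear and non-negative on the cone of $Y$ at $y$. By the above, its zero set is a face whose linear span injects into the span of the cone of $B'$. Hence the regular monomials which vanish only on divisors with $a(P)>0$, together with the monomials from $B'$, span the lattice of monomials over $\bQ$. It follows that near $y$ the bundle $\Omega^1_{Y/B'}(\log)$ has a basis
$$d\log z_1,\dots,d\log z_k,\ dz_{k+1},\dots,dz_n,$$
where all $z_i$ are regular and $z_1,\dots,z_k$ are such monomials. We can then write
$$\sigma=\psi\cdot(d\log z_1\wedge\dots\wedge d\log z_k\wedge dz_{k+1}\wedge\dots\wedge dz_n)^{r'},$$
where $\psi$ is regular and $z_1\cdots z_k$ divides a power of $\psi$.

Cover $Y$ by finitely many affine charts of this kind, and decompose the preimage of $\kB$ accordingly. On each piece we have $\log|z_i|\lesssim0$ and $\log|\psi|\lesssim r'\alpha\log|z_1\cdots z_k|$ for some $\alpha>0$. For general $b'\in B'$ over $b$, the morphism $Y_{b'}\to X_b$ is birational.

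Let $v=\infty$. The measure $|e|_\rho^{-2\beta}\mu_\rho$ is bounded on each piece by a constant times $|\sigma\wedge\bar\sigma|^{1/r'}$. By B\'ezout's theorem, the maps $z\colon Y_{b'}\dashrightarrow\bA^n$ have bounded degree. So the mass of the piece is at most a constant times the integral of $|z_1\cdots z_k|^{2\alpha-2}$ over a fixed polydisc, which is finite.

Let $v=p$. The bounds on the coordinates of the charts define finitely many compact subsets of $Y_{b'}^{\an}$. They contain all classical points, so they cover $Y_{b'}^{\an}$. At a divisorial point $w$ in one of them, \eqref{eq: dlog} gives
$$-\beta\log|e|_\rho(w)-A_\rho(w)\approx\tfrac1{r'}\log|\sigma|_w\lesssim0.$$
This completes the proof.
\end{proof}

\subsection{Energy at finite level}

Fix $j\geq1$ and assume that $B$ is connected. Put $N_k=h^0(X,H^{jk})$. For a basis $t$ of $H^0(X,H^j)$, let $\sz(t)\geq0$ be the least number such that
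$$\big|\log\|\textstyle\sum a_it_i\|_\rho-\log|a|\big|\le\sz(t)\quad\text{for all }a\ne0.$$
Consider the determinants of all $N_k$-tuples of monomials of degree $k$ in $t$, taken in a local trivialization of $f_*H^{jk}$. Let $w_k(t)$ be the logarithm of the norm of the vector that they form. The next lemma is an adelic form of the comparison between Hilbert and Chow weights (cf. \cite{EF02}).

\begin{lemma}\label{lem: KM}
\begin{enumerate}
\item For a local generator $\xi$ of $\langle H^{n+1}\rangle$ on $B$, we have $\log\|\xi\|_\rho\approx0$.
\item There are $k_0$ and $C$ such that, for each fixed $k\ge k_0$,
$$\Big|\frac{w_k(t)}{jkrN_k}-E(\phi_t,\rho)\Big|\lesssim\frac Ck\sz(t).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a Hilbert scheme of a projective space over $\bZ$, with fixed Hilbert polynomial. For $k\ge k_0$, let $\lambda_k$ be the determinant of the direct image of $\mO(k)$. It is generated by wedges of monomials, which define a metric on it. By \cite{KM76} (see \cite[Appendix A]{BE21}) there is an isomorphism
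$$\bigotimes_{i=0}^{n+1}\lambda_{k+i}^{(-1)^{n+1-i}\binom{n+1}i}\cong\langle\mO(1)^{n+1}\rangle,$$
which on each fiber depends only on the polarized scheme and not on its embedding. Give the right side the Deligne metric of the Fubini--Study metric. At finite places, the metrics on both sides are those of the models over $\bZ$. At $\infty$, they are continuous on the closure of the locus of integral subschemes (\cite{Mor99}), which is compact. Pulling back by the embedding $s$ proves (1). We also see that, on this locus, the isomorphism preserves logarithms of norms up to an adelic constant.

Let $t^0$ be a local basis of $f_*H^j$. Then $\phi_{t^0}\approx\rho$ and $w_k(t^0)\approx0$. Apply the preceding observation to the two embeddings $t$ and $t^0$ of $(X,H^j)$, and subtract. With $\nabla$ the forward difference in $k$ and $d_j=(H^j)^n$, we obtain
$$\nabla^{n+1}w_k(t)\approx(n+1)\,d_j\,jr\,E(\phi_t,\rho)$$
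for each $k\ge k_0$. Summation gives
$$w_k(t)\approx\sum_{i=0}^n\binom{k-k_0}i\nabla^iw_{k_0}(t)+\binom{k-k_0}{n+1}(n+1)\,d_j\,jr\,E(\phi_t,\rho).$$
By Lemma \ref{lem: norms}(1), $|w_i(t)|\lesssim iN_i\sz(t)$ for $k_0\le i\le k_0+n$, and $|E(\phi_t,\rho)|\lesssim\sz(t)$. Since $N_k=d_jk^n/n!+O(k^{n-1})$, statement (2) follows.
\end{proof}

For the family over $B_{\mK}$, Lemmas \ref{lem: entropy} and \ref{lem: KM}(1) show that on every bounded set
\begin{equation}\label{eq: reference}
E_v(\rho)\approx0\quad\text{and}\quad\fM_v(\rho)\lesssim0.
\end{equation}

\subsection{Bounded representatives of orbits}

\begin{lemma}\label{lem: orbits}
Let a connected algebraic group $G$ act on a separated scheme $B$ of finite type over $\Qbar$. Suppose that every morphism from a punctured smooth curve germ to $B$ extends over the puncture, after a finite base change and a translation by a morphism from the punctured germ to $G$. Then there is a bounded set $\kB$ with $G(F_v)\cdot\kB_v=B(F_v)$ for all $v$.
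\end{lemma}

\begin{proof}
By noetherian induction, it suffices to treat the points in a dense open subset of a given irreducible subvariety $Y\subset B$. We may assume that $Y$ is affine, with projective compactification $\bar Y$. Let $W\subset\bar Y\times B$ be the closure of $\{(y,gy)\}$. After shrinking $Y$, the morphism $W\to\bar Y$ is flat over $Y$, and its fiber over $y\in Y$ is the closure of $Gy$.

By flattening \cite{RG71}, there is a blow-up $Y'\to\bar Y$, an isomorphism over $Y$, such that the strict transform $W'\subset Y'\times B$ is flat over $Y'$. Every closed point of $Y'$ is the limit of a punctured curve germ in $Y$, so the hypothesis shows that $W'\to Y'$ is surjective. Hence there is a finite surjection $Y''\to Y'$ which lifts to $W'$ Zariski locally on $Y''$ (\cite[Tag 0CNX]{Stacks}).

As $Y''$ is projective, its points form a bounded set. Their images under the local lifts form a bounded set in $B$, which meets the Zariski closure of $Gy$ for all $y\in Y(F_v)$. Enlarge it to a bounded set $\kB$ such that each $\kB_v$ is open in the $v$-adic topology. An orbit is $v$-adically dense in its Zariski closure, so $\kB_v$ meets the orbit itself.
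\end{proof}

\section{Extension and approximation}\label{sec: extension}

In this section we approximate an admissible metric by a Fubini--Study metric of fixed level, simultaneously at all places.

\subsection{Extension from a point}

We use the following form of Kodaira vanishing.

\begin{theorem}{\rm (\cite[Theorem 1.2(2)]{Bha20})}\label{thm: Bhatt}
Let $K/\bQ_p$ be finite. Let $\mY$ be a proper flat integral $\mO_K$-scheme of relative dimension $n$, and $H$ a semiample and big line bundle on it. For every $a\geq1$, there is a finite surjection onto $\mY$ along which the pullback of $H^i(\mY\otimes\mO_K/p^a,H^{-k})$ is zero for all $i<n$ and $k>0$.
\end{theorem}

The $p$-adic case of the next proposition is a variant of the lifting theorems in \cite{BMP23}. We give a direct proof.

\begin{proposition}\label{prop: OT}
Let $X$ be a normal projective $n$-fold over $F_v$, and $\pi\colon X\to\bP^n$ a finite morphism. Give $H=\pi^*\mO(1)$ the Fubini--Study metric. Let $\psi$ be an admissible metric on $H^m$, let $z\in X(F_v)$ be a point at which $\pi$ is \'etale, and let $\Sigma$ be a test set. Then there is $\eta\in H^0(X,\omega_X\otimes H^{n+1}\otimes H^m)$ with $|\eta/\pi^*\Omega|_\psi(z)=1$ such that
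$$\int_X|\eta|^2\le C_n\quad(v=\infty),\qquad\qquad\max_{w\in\Sigma}|\eta|_w\le1\quad(v=p).$$
Here the factor $H^m$ is measured with $\psi$, and $C_n$ depends only on $n$.
\end{proposition}

\begin{proof}
After an isometric change of coordinates, $\pi(z)=[1:0:\dots:0]$.

For $v=\infty$, take an affine open subset of the \'etale locus which contains $z$ and no other point of its fiber. On it, apply the Ohsawa--Takegoshi--Manivel theorem \cite[Theorem 4.1]{Dem00} to the section $e^{-1}(x_1,\dots,x_n)$ of $H^{\oplus n}$, whose zero set is $z$. The curvature hypotheses hold because the logarithm of the norm of this section is $\pi^*\omega_{\rm FS}$-psh, while $H^{n+1}\otimes H^m$ has curvature at least $(n+1)\pi^*\omega_{\rm FS}$. The resulting $L^2$ section extends to the smooth locus of $X$, and hence to $X$.

Now let $v=p$. We divide the proof into three steps.

\medskip

\textbf{Step 1}. \textit{We pass to a cover on which $\psi$ dominates a single section.}
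Write $\psi=\frac1k\log\max_i|f_i|$, and choose $f$ among the $f_i$ attaining the maximum at $z$. Let $Y\to X$ be a component of the normalized cyclic cover $\zeta^k=f$. It is \'etale over $z$. The section $\zeta\in H^0(Y,H^m)$ satisfies $|\zeta|_\psi\le1$, with equality at a chosen point $y$ over $z$.

Choose $K/\bQ_p$ finite and large enough, with ring of integers $\mO$. Let $\mX$ be a normal projective model on which $\pi$ is a morphism and the points of $\Sigma$ are components of the special fiber. Let $\mY$ be its normalization in $Y$. Then $H$ is semiample and big on $\mY$, and $y$ extends to an $\mO$-point along which $x_1,\dots,x_n$ vanish.

\medskip

\textbf{Step 2}. \textit{We construct an integral form on $\mY$ with prescribed residues.}
Let $\mC$ be the Koszul complex of $x_1,\dots,x_n$ twisted by $H^{-1}$. Its term in degree $-i$ is a sum of copies of $H^{-1-i}$. For an $\mO$-module $A$, projection to the last term and evaluation along $y$ give maps
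$$\partial\colon\mathbb H^0(\mY,\mC\otimes A)\to H^n(\mY,H^{-n-1}\otimes A),\qquad{\rm ev}\colon\mathbb H^0(\mY,\mC\otimes A)\to A.$$
We claim that $\ker\partial\subset\ker{\rm ev}$ for $A=K/\mO$. Let $\mY^+$ be the absolute integral closure of $\mY$. Applying Theorem \ref{thm: Bhatt} to all finite covers, we get $H^i(\mY^+,H^{-1-i}\otimes K/\mO)=0$ for $i<n$. So $\partial$ is injective on $\mY^+$. The point $y$ lifts to an $\mO_{\bar K}$-point of $\mY^+$, and $K/\mO\to\bar K/\mO_{\bar K}$ is injective. This proves the claim.

Let $\Lambda$ be the image of $H^n(\mY,H^{-n-1})$ in $H^n(\mY_K,H^{-n-1})$. By the claim, if $\xi\in\mathbb H^0(\mY,\mC\otimes K)$ and $\partial\xi\in\Lambda$, then ${\rm ev}(\xi)\in\mO$. Hence there is an $\mO$-linear functional on $\Lambda$ whose composition with $\partial$, over $K$, is ${\rm ev}$. By Grothendieck duality it is given by a section $\eta'\in H^0(\mY,\omega_{\mY/\mO}\otimes H^{n+1})$.

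The space $\mathbb H^0(\mY,\mC\otimes K)$ is the coordinate ring of the finite fiber $\{x_1=\dots=x_n=0\}\subset\mY_K$. If $\xi$ is the idempotent of an \'etale point $y'$ of this fiber, then the pairing of $\eta'$ with $\partial\xi$ is the residue $\pm(\eta'/\pi^*\Omega)(y')$. So, up to sign, $\eta'/\pi^*\Omega$ equals $1$ at $y$ and $0$ at the other points over $z$.

\medskip

\textbf{Step 3}. \textit{We take the trace.}
Put $\eta={\rm Tr}_{Y/X}(\zeta\eta')$. Then $(\eta/\pi^*\Omega)(z)=\pm\zeta(y)$, which has norm one. For $w\in\Sigma$, choose a rational section $\epsilon$ of $H^m$ with $|\epsilon|_\psi(w)=1$; this is possible as $K$ is large. Then $\zeta/\epsilon$ is integral over the local ring of $\mX$ at $w$. The trace maps $\omega_{\mY/\mO}$ into $\omega_{\mX/\mO}$, so $|\eta|_w\le1$.
\end{proof}

\subsection{Approximation}

We return to a framed family and a bounded set, with $g$ and $q$ as in \eqref{eq: g}. The following is a version of Demailly's approximation \cite{Dem92}. It is important that the level $j$ does not depend on the bounded set.

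\begin{proposition}\label{prop: approx}
Fix $\theta\in(0,1)$ and an integer $j\ge(q+2)/\theta$. Let $\phi=\rho+u$ be admissible with $-T\le u\le0$, and let $\Sigma$ be a test set. Then $H^0(X,H^j)$ has a basis $t$ such that:
\begin{enumerate}
\item $-jrT\lesssim\log\|\sum a_it_i\|_\rho-\log|a|\lesssim0$ for all $a\ne0$, and $-T\lesssim\phi_t-\rho\lesssim0$;
\item $a_\rho(\Sigma\cap\{\phi_t>\phi+\theta T\})\gtrsim2T$;
\item $\phi_t\gtrsim\phi+\frac1{jr}\log|g|_\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enlarge $\Sigma$ to contain the support of $\MA(\rho)$. Put $m=j-q$, and define a norm on $H^0(X,H^j)$ by
$$\log\mN(\tau):=Z_\rho(\log|\tau|_\rho-mru;\Sigma).$$
It is Hermitian for $v=\infty$. For $v=p$ it comes from a lattice over a finite extension of $\bQ_p$. In both cases it has an orthonormal basis $t$.

By \eqref{eq: Jensen} and Lemmas \ref{lem: norms} and \ref{lem: entropy}, we have $\log\mN(\tau)\gtrsim\log\|\tau\|_\rho$. By Proposition \ref{prop: klt} with $\beta=0$, we have $\log\mN(\tau)\lesssim\log\|\tau\|_\rho+jrT$. This proves the first part of (1). The second part follows by comparing $t$ with a local basis of $f_*H^j$.

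Since $\mN(t_i)=1$ for all $i$, we have $Z_\rho(jr(\phi_t-\rho)-mru;\Sigma)\lesssim0$. On the set $\{\phi_t>\phi+\theta T\}$,
$$jr(\phi_t-\rho)-mru\ge jr\theta T+qru\ge(j\theta-q)rT\ge2T.$$
This proves (2).

Let $z$ be a classical point at which $\pi$ is \'etale. Take $\eta$ from Proposition \ref{prop: OT} with $\psi=mr\phi$, and put
$$\tau:=\eta\cdot(\pi^*\Omega)^{r-1}=g\cdot\eta/\pi^*\Omega\in H^0(X,H^j).$$
Then $|\tau|_\rho(z)=|g|_\rho(z)e^{mru(z)}$. The bound on $\eta$ and $\chi\approx\rho$ give $\log\mN(\tau)\lesssim\frac{r-1}r\log\|g\|_\rho\lesssim0$. Since $|\tau|_\rho\le\mN(\tau)e^{jr(\phi_t-\rho)}$ and $u\le0$, we get (3) at $z$. Such points are dense in $X^{\an}$, so (3) holds everywhere.
\end{proof}

\section{Sublevel sets}\label{sec: sublevel}

In this section we fix a framed family \emph{with K-semistable fibers} and a bounded set. Recall that a \emph{basis type divisor} of $H^i$ is $\frac1{irN}\dv(e_1\cdots e_N)$, where $e_1,\dots,e_N$ is a basis of $H^0(X,H^i)$.

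\begin{lemma}\label{lem: cover}
Fix a rational number $\beta\in(0,1)$. Let $U_i\subset B$ be the set of points $b$ such that $(X_b,\Delta_b+\beta D)$ is klt for every basis type divisor $D$ of $H^i$ on the geometric fiber. Then $U_i$ is open, and each point of $B$ lies in $U_i$ for all large $i$.
\end{lemma}

\begin{proof}
The second assertion holds because the thresholds of basis type divisors converge to $\delta\ge1$ (\cite{BJ20}; see \cite{Xu25} for pairs).

The bases for which the pair is not klt form a closed subset of the frame bundle of $f_*H^i$. Its image $B\setminus U_i$ is constructible, so it suffices to show that it is stable under specialization. Consider a discrete valuation ring mapping to $B$, and suppose that $A(P)\le\beta\ord_P(D)$ for a divisor $P$ over the generic fiber and a basis type divisor $D$. The number $\ord_P(D)$ is maximal for bases compatible with the filtration by $\ord_P$. We can choose such a basis which is also a basis over the valuation ring. Its specialization then lies in the closed subset.
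\end{proof}

\begin{proposition}\label{prop: sublevel}
Fix $\varepsilon>0$. For every admissible $\phi=\rho+u$ with $-T\le u\le0$,
$$a_\rho(\{u=-T\})\gtrsim E(\phi,\rho)+(1-\varepsilon)T.$$
\end{proposition}

\begin{proof}
Choose a rational $\theta\in(0,1)$ with $(n+3)\theta\le\varepsilon$, and put $\beta=1-\theta$. It suffices to prove the estimate on $\Sigma\cap\{u=-T\}$, uniformly in the test set $\Sigma$. Take $j$ and $t$ as in Proposition \ref{prop: approx}. By part (2) of that proposition and $E(\phi,\rho)\le0$, we only need to treat
$$S:=\{\phi_t-\rho\le-(1-\theta)T\}.$$

By \eqref{eq: energy}, Proposition \ref{prop: approx}, \eqref{eq: CLN} and Lemma \ref{lem: norms},
$$E(\phi,\phi_t)\le\int(\phi-\phi_t)\,\MA(\phi_t)\lesssim-\frac1{jr}\int\log|g|_\rho\,\MA(\phi_t)\lesssim\frac{nq}jT\le n\theta T.$$
Moreover $\sz(t)\lesssim jrT$. So Lemma \ref{lem: KM} gives, for each sufficiently large $k$,
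\begin{equation}\label{eq: weight}
\frac{w_k(t)}{jkrN_k}\gtrsim E(\phi,\rho)-(n+1)\theta T.
\end{equation}
By Lemma \ref{lem: cover}, finitely many of the sets $U_{jk}$ with such $k$ cover $B$. We may therefore assume that $B=U_{jk}$ and that $f_*H^{jk}$ is trivialized.

Choose $N_k$ monomials of degree $k$ in $t$ whose determinant has the largest absolute value, and apply the Cartan decomposition to their matrix. This gives an orthonormal frame $e_1,\dots,e_{N_k}$ for the trivialization, and scalars $\lambda_i$ with $\sum\log|\lambda_i|\approx w_k(t)$. Each $\lambda_ie_i$ is a combination of the chosen monomials with coefficient vector of norm one, so
$$\log|\lambda_ie_i|_\rho\le jkr(\phi_t-\rho).$$
Put $e=e_1\cdots e_{N_k}$. Summing over $i$ and using \eqref{eq: weight}, we find that on $S$
$$-\frac{\log|e|_\rho}{jkrN_k}\gtrsim E(\phi,\rho)+T-(n+2)\theta T.$$

The orthonormal frames over $\kB$ form a bounded set in $B\times\GL_{N_k}$. Since $B=U_{jk}$, Proposition \ref{prop: klt} applies over this base to the section $e$ with coefficient $\beta/(jkrN_k)$. Hence
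$$a_\rho(S)\gtrsim\beta\big(E(\phi,\rho)+T-(n+2)\theta T\big)\ge E(\phi,\rho)+T-(n+3)\theta T.$$
This proves the proposition.
\end{proof}

\begin{corollary}\label{cor: almost}
Fix $\varepsilon>0$. For every admissible $\phi=\rho+u$,
$$Z_\phi\big(\varepsilon(u-\sup u)\big)\lesssim-E(\phi,\rho).$$
In particular, $Z_\phi(0)\lesssim-E(\phi,\rho)+\varepsilon\osc u$.
\end{corollary}

\begin{proof}
We may assume that $\sup u=0$. Let $0\le T\in\log|F_v^\times|$. Applying Proposition \ref{prop: sublevel} to $\rho+\max\{u,-T\}\ge\phi$, we get
$$a_\rho(\{u\le-T\})\gtrsim E(\phi,\rho)+(1-\varepsilon/2)T.$$
For $v=p$, take $T=-u(w)$ at each divisorial point $w$. For $v=\infty$, take $T=i\in\bZ_{\ge0}$. Then
$$Z_\phi(\varepsilon u;\{-i-1<u\le-i\})\lesssim-E(\phi,\rho)-\varepsilon i/2,$$
and we sum the corresponding integrals over $i$.
\end{proof}

\section{Uniform coercivity}\label{sec: coercive}

In this section we remove the loss $\varepsilon$ and prove Theorem \ref{main: local}. Let $\gamma$ be as in Lemma \ref{lem: gap}. For a bounded set $\kB$ in $B_{\mK}$ and a pair $(X,\Delta)\in\mK$ over $F_v$, put
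$$\mR=\mR(X,\Delta):=\{\phi_s\mid(X,\Delta,s)\in\kB_v\}.$$

\begin{theorem}\label{thm: coercive}
There is a bounded set $\kB$ in $B_{\mK}$ with the following property. For every place $v$ and every $(X,\Delta)\in\mK$ over $F_v$, the set $\mR$ is non-empty, and every admissible metric $\phi$ satisfies
$$\fM_v(\phi)\gtrsim\frac\gamma8\inf_{\rho\in\mR}J(\phi,\rho).$$
\end{theorem}

\begin{proof}
We first fix the parameters. Put
$$\theta=\frac\gamma{24(n+1)^2},\qquad\kappa=\frac\gamma{4(n+1)}.$$
Choose an integer $j\ge(q+2)/\theta$, and then an integer $k$ with $h^0(X,H^j)\le\theta k$ for all pairs in $\mK$. For nonzero sections $\tau=(\tau_1,\dots,\tau_k)$ of $H^j$, write
$$D_\tau:=\frac1{jkr}\sum_i\dv\tau_i\sim_\bQ L,\qquad\log|D_\tau|_\phi:=\frac1{jkr}\sum_i\log|\tau_i|_\phi.$$

\medskip

\textbf{Step 1}. \textit{We construct $\kB$ from the perturbed pairs.}
Let $B'$ be the space of tuples $(X,\Delta,s,\tau)$ such that $(X,\Delta,s)\in B_{\mK}$ and $(X,\Delta+\gamma D_\tau)$ is a K-semistable log Fano pair. It is open in a vector bundle over $B_{\mK}$. On each connected component, a group $\GL\times\bG_m^k$ acts by changing $s$ and rescaling the $\tau_i$.

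We check the hypothesis of Lemma \ref{lem: orbits}. The method of filling in a perturbed family and returning to the original boundary by boundedness appears in \cite{ADL24} and \cite[Section 8.1]{LZ24}. Given a punctured curve germ in $B'$, apply Theorem \ref{thm: moduli} to the perturbed pairs. After a finite base change, they extend to a family $(\mX,\Delta+\gamma D)$ with K-semistable central fiber. This fiber is an irreducible principal divisor, so $D\sim_\bQ-K_{\mX}-\Delta$ over the germ. Hence
$$K_{\mX}+\Delta+\gamma D\sim_\bQ(1-\gamma)(K_{\mX}+\Delta),$$
and $(\mX,\Delta)$ is a $\bQ$-Gorenstein family of log Fano pairs. For every divisor $P$ over $X_0$,
$$A_{X_0,\Delta_0}(P)\ge A_{X_0,\Delta_0+\gamma D_0}(P)\ge(1-\gamma)S_{X_0,\Delta_0}(P).$$
By Lemma \ref{lem: gap}, $(X_0,\Delta_0)\in\mK$. Choose a basis of the sections of $H$ over the germ, and rescale each $\tau_i$ to be regular and nonzero on $X_0$. This gives the required extension.

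By Lemma \ref{lem: orbits}, there is a bounded set $\kB'$ in $B'$ which meets every orbit. Let $\kB$ be its image in $B_{\mK}$.

The pairs $(X,\Delta+\gamma D_\tau)$ form a framed family over $B'$. Indeed, $\tau_1\cdots\tau_k$ identifies their anticanonical bundle with $(1-\gamma)L$. We frame it by all ordered monomials of a suitable degree in $s$, so that the reference metric is $(1-\gamma)\phi_s$. Corollary \ref{cor: almost} for this family says that
\begin{equation}\label{eq: twisted}
Z_\psi(-\gamma\log|D_\tau|_\psi)\lesssim-(1-\gamma)E(\psi,\phi_s)+\theta\osc(\psi-\phi_s)
\end{equation}
for $(X,\Delta,s,\tau)\in\kB'_v$ and every admissible metric $\psi$ on $L$.

\medskip

\textbf{Step 2}. \textit{We attach a perturbation to each basis of $H^0(X,H^j)$.}
Given a basis $t_1,\dots,t_N$, put
$$\tau_i=\sum_{l=1}^Ni^{\,l-1}t_l,\qquad1\le i\le k.$$
Any $N$ of the $\tau_i$ form a basis, so fewer than $N$ of them vanish at any point. Locally we therefore have $D_\tau\le\theta D'$ for some effective $D'\sim_\bQ L$. The $\alpha$-invariant of a K-semistable pair is at least $\frac1{n+1}\ge\theta$ (\cite{BJ20}), so $(X,\Delta+D_\tau)$ is log canonical. It follows that
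$$A_{X,\Delta+\gamma D_\tau}\ge(1-\gamma)A_{X,\Delta}\ge(1-\gamma)S_{X,\Delta}=S_{X,\Delta+\gamma D_\tau}.$$
Thus $(X,\Delta+\gamma D_\tau)$ is K-semistable. By Step 1 there are a basis $s'$ and a rescaling $\tau'$ of $\tau$ with $(X,\Delta,s',\tau')\in\kB'_v$. In particular, $\mR\neq\emptyset$.

\medskip

\textbf{Step 3}. \textit{We choose two reference metrics and compare them.}
Let $\phi$ be admissible, put $J^*=\inf_{\rho\in\mR}J(\phi,\rho)$, and let $\varsigma>0$. No adelic constant below depends on $\varsigma$. Choose $T\in\log|F_v^\times|$ and then $\rho\in\mR$ such that
$$2(n+1)J^*<T\le2(n+1)J^*+\varsigma,\qquad2(n+1)J(\phi,\rho)\le T.$$
Adding a constant to $\phi$, we may assume that $u:=\phi-\rho$ has supremum $0$. Put
$$E_0:=E(\phi,\rho)\le0,\qquad\psi:=\rho+\max\{u,-T\}.$$
Let $\Sigma$ be a test set containing the support of $\MA(\phi)$, and let $t$ be the basis given by Proposition \ref{prop: approx} for $\psi$ and $\Sigma$. Step 2 gives $\tau$, $\tau'$, and a second reference metric $\rho':=\phi_{s'}\in\mR$. By \eqref{eq: reference}, $E(\rho,\rho')\approx0$ and $E(\phi,\rho')\approx E_0$. Put
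$$Q:=\sup(\psi-\rho')-E(\phi,\rho'),\qquad W:=\sup|\rho-\rho'|.$$
Since $Q\ge J(\phi,\rho')\ge J^*$, we have
\begin{equation}\label{eq: T}
T\le2(n+1)Q+\varsigma.
\end{equation}
As $\rho\le\psi+T$, we have $\sup(\rho-\rho')\lesssim Q+T$. Lemma \ref{lem: norms}(1), applied to the members of $s'$, and \eqref{eq: energy} give
$$\sup(\rho'-\rho)\lesssim\int(\rho'-\rho)\,\MA(\rho)\le(n+1)J(\rho,\rho')-\sup(\rho-\rho')\approx n\sup(\rho-\rho').$$
Therefore
\begin{equation}\label{eq: W}
W\lesssim n(Q+T).
\end{equation}

\medskip

\textbf{Step 4}. \textit{We bound the sections $\tau_i$ from below in the metric $\rho'$.}
Put
$$\Lambda:=\frac1{jkr}\sum_{i=1}^k\log\|\tau_i\|_{\rho'},\qquad R:=\sup(\phi_t-\rho')\approx\frac1{jr}\max_l\log\|t_l\|_{\rho'}.$$
We have $\log|g|_\rho\ge\log|g|_{\rho'}-qrW$ and $\log\|g\|_{\rho'}\gtrsim-qrW$. So Proposition \ref{prop: approx}(3) and Lemma \ref{lem: norms}(2) for $\rho'$ give
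$$R\gtrsim\sup(\psi-\rho')-2\theta W.$$

The $t_l$ are combinations of any $N$ of the $\tau_i$, with coefficients in a fixed finite set of rational numbers. Hence $\frac1{jr}\log\|\tau_i\|_{\rho'}\gtrsim R$ for all but at most $N-1\le\theta k$ indices $i$. By Proposition \ref{prop: approx}(1), $R\lesssim W$, and $\frac1{jr}\log\|\tau_i\|_{\rho'}\gtrsim-T-W$ for every $i$. Thus
\begin{equation}\label{eq: Lambda}
\Lambda\gtrsim R-\theta(T+2W)\gtrsim\sup(\psi-\rho')-\theta(T+4W).
\end{equation}

\medskip

\textbf{Step 5}. \textit{We gain a multiple of $T$ on the set $S:=\Sigma\cap\{u\ge-T\}$.}
On $S$ we have $\phi=\psi$. Let $S_1=S\cap\{\phi_t\le\psi+\theta T\}$ and $S_2=S\setminus S_1$.

By Lemma \ref{lem: norms}(1), $\log\|\tau_i'\|_{\rho'}\approx0$. Hence on $S_1$
$$\log|D_{\tau'}|_\psi\approx\log|D_\tau|_\psi-\Lambda\lesssim\phi_t-\psi-\Lambda\le\theta T-\Lambda.$$
Apply \eqref{eq: twisted} at the point $(X,\Delta,s',\tau')$, noting that $\osc(\psi-\rho')\le T+2W$. Together with \eqref{eq: Lambda} and $\psi\ge\phi$, it gives
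\begin{align*}
a_\phi(S_1)&\gtrsim(1-\gamma)E(\psi,\rho')+\gamma(\Lambda-\theta T)-\theta(T+2W)\\
&\gtrsim E_0+\gamma Q-\theta(3T+6W).
\end{align*}
By \eqref{eq: T} and \eqref{eq: W}, $3T+6W\lesssim12(n+1)^2Q+(6n+3)\varsigma$. The choice of $\theta$ and \eqref{eq: T} now yield
$$a_\phi(S_1)\gtrsim E_0+\tfrac\gamma2Q-\theta(6n+3)\varsigma\ge E_0+\kappa T-\varsigma.$$
On the other hand, Proposition \ref{prop: approx}(2) gives
$$a_\phi(S_2)\ge a_\rho(S_2)-T\gtrsim T\ge E_0+\kappa T.$$
We conclude that
\begin{equation}\label{eq: gain}
a_\phi(S)\gtrsim E_0+\kappa T-\varsigma.
\end{equation}

\medskip

\textbf{Step 6}. \textit{We estimate the entropy.}
Define $f=E_0+\kappa T$ on $\{u\ge-T\}$, and $f=E_0+\frac\kappa2u$ on $\{u<-T\}$. By \eqref{eq: gain} and Corollary \ref{cor: almost} with $\varepsilon=\kappa/2$, we have $Z_\phi(f;\Sigma)\lesssim\varsigma$.

By \eqref{eq: energy}, $\int(-u)\,\MA(\phi)\le(n+1)J(\phi,\rho)\le T/2$. In particular, the set $\{u\ge-T\}$ has $\MA(\phi)$-mass at least $1/2$. So \eqref{eq: Jensen} gives
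$$\Ent(\phi)\gtrsim E_0+\frac{\kappa T}2-\frac{\kappa T}4-\varsigma\ge E_0+\frac\gamma8J^*-\varsigma.$$
Finally, $E_v(\phi)=E_0+E_v(\rho)\approx E_0$. Letting $\varsigma\to0$ completes the proof.
\end{proof}

\begin{corollary}\label{cor: local}
We have $\inf_\phi\fM_v(\phi)\approx0$, uniformly for $(X,\Delta)\in\mK$ over $F_v$. If $(X,\Delta)\in\mK$ is defined over a number field, then the metric induced by any given model minimizes $\fM_v$ at all but finitely many primes.
\end{corollary}

\begin{proof}
The lower bound is Theorem \ref{thm: coercive}, and the upper bound is \eqref{eq: reference} applied to $\rho\in\mR$.

For the second assertion, choose a basis $s$ of $H^0(X,H)$ over the number field. The conjugates of $(X,\Delta,s)$ form a bounded set. By \eqref{eq: reference}, $\fM_v(\phi_s)\le0$ at almost all primes. At almost all primes, the infimum of $\fM_v$ is $0$ and the given model induces $\phi_s$.
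\end{proof}

\section{The modular height is a Weil height}

In this section we add up the local estimates.

\begin{theorem}\label{thm: Weil}
The function $h(X,\Delta)-\frac1{(n+1)V}h_{\CM}([X,\Delta])$ is bounded on the pairs in $\mK$ defined over number fields.
\end{theorem}

\begin{proof}
Let $(\mX,\bar\mL)$ be a metrized model over $\mO_K$. Base change to a finite extension, followed by normalization, does not increase $h(\mX,\bar\mL)$. Indeed, the base change is Gorenstein at the generic points of the closed fibers, and the relative canonical divisor of the normalization is the pullback minus the conductor. By \cite{BLR95}, we may therefore compute $h(X,\Delta)$ using only models with reduced fibers.

Such a model gives an admissible metric $\phi_\iota$ for every embedding $\iota\colon K\to F_v$. The second and third terms in Definition \ref{def: height} then add up to $\sum_{v,\iota}\Ent(\phi_\iota)$. The arithmetic degree of the Deligne pairing is $\bar\mL^{n+1}$, so
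$$\sum_{v,\iota}E_v(\phi_\iota)=\frac{\bar\mL^{n+1}+[K:\bQ]\,h_{\CM}([X,\Delta])}{(n+1)V}.$$
Consequently,
\begin{equation}\label{eq: global}
h(\mX,\bar\mL)-\frac{h_{\CM}([X,\Delta])}{(n+1)V}=\frac1{[K:\bQ]}\sum_v\ \sum_{\iota\colon K\to F_v}\fM_v(\phi_\iota).
\end{equation}
By Theorem \ref{thm: coercive} and \eqref{eq: reference}, there is an adelic constant $(c_v)$, independent of $(X,\Delta)$, such that $\fM_v\ge-c_v$ on all admissible metrics and $\fM_v\le c_v$ on $\mR$. For each $v$ there are $[K:\bQ]$ embeddings. So \eqref{eq: global} is at least $-\sum_vc_v$.

For the upper bound, choose a basis $s$ of $H^0(X,H)$ over $K$. As in Corollary \ref{cor: local}, $\fM_v(\phi_s)\le0$ outside a finite set of places of $K$, which we take to contain the infinite places. At each place in this set, choose a basis over the algebraic closure of the completion whose Fubini--Study metric lies in $\mR$. After a finite extension of $K$, we may assume that these bases are defined over the completions.

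The local lattices spanned by these bases, and by $s$ at the remaining primes, determine an $\mO_K$-lattice in $H^0(X,H)$. Let $\mX$ be the normalization of the closure of $X$ in the corresponding projective bundle. Put $\mL=\frac1r\mO(1)$, with the chosen metrics at infinity. After a further extension and normalization, which does not change the metrics, the fibers are reduced. For this model, \eqref{eq: global} is at most $\sum_vc_v$.
\end{proof}

\begin{corollary}\label{cor: Northcott}
Fix real numbers $C_1$ and $C_2$. Up to isomorphism over $\Qbar$, there are only finitely many K-polystable pairs $(X,\Delta)\in\mK$ which are defined over a number field of degree at most $C_1$ and satisfy $h(X,\Delta)\le C_2$. The same holds for K-semistable pairs up to $S$-equivalence.
\end{corollary}

\begin{proof}
By Theorem \ref{thm: Weil}, the moduli points of these pairs have bounded degree and bounded height $h_{\CM}$. Since $\lambda$ is ample, Northcott's theorem shows that there are finitely many such points. Each point of $M^{\Kps}(\Qbar)$ corresponds to one $S$-equivalence class, and this class contains exactly one K-polystable pair.
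\end{proof}

\end{document}
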